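# Measure equivalence in positive characteristic and homological fibring of hyperbolic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Gaboriau's proportionality theorem for the $L^2$-Betti numbers of virtually special groups over an arbitrary field. We use it to prove the mod $p$ Singer conjecture, for every prime $p$, for finite-volume hyperbolic manifolds of dimension at most $12$ with virtually RFRS fundamental group. Consequently, every closed arithmetic hyperbolic manifold of simplest type and dimension $5$, $7$, $9$ or $11$ has a finite cover that fibres homologically over the circle, over all fields at once.

## 1. Introduction

Odd-dimensional hyperbolic manifolds are conjectured to virtually fibre over the circle [Ki25, Conjectures 4.8 and 4.11]. This problem motivates the obstruction theory of Hughes and Lück [HL]. The primary obstructions are the $L^2$-Betti numbers $b_j^{(2)}(\Gamma;\mathbb F)$, one family for each field $\mathbb F$. They are defined when $\Gamma$ is virtually RFRS. This includes all cubulated closed hyperbolic manifolds [Ag08, Ag13] and all arithmetic hyperbolic manifolds of simplest type [BHW].

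The following was known.

* In characteristic zero, the $L^2$-Betti numbers of hyperbolic manifolds vanish outside the middle degree [Do]. Those of measure equivalent groups are proportional [Ga]. Both proofs are analytic.
* In characteristic $p$ the numbers can be different. Avramidi, Okun and Schreve disproved the mod $p$ Singer conjecture for closed aspherical $7$-manifolds [AOS1]. They also used these obstructions to find odd-dimensional Gromov-hyperbolic manifolds that do not virtually fibre [AOS2].
* For RFRS groups, vanishing is equivalent to virtual homological fibring, by Kielak [Ki20], Fisher [Fi] and Fisher–Italiano–Kielak [FIK]. For odd-dimensional hyperbolic manifolds this gives fibring over $\mathbb Q$, and over $\mathbb F_p$ outside an undetermined finite set of primes. It settles the mod $p$ Singer conjecture for RFRS hyperbolic manifolds of dimension at most $4$.
* Particular cusped manifolds fibre in dimension $5$ [IMM] and dimension $7$ (see [Guo]).

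To my knowledge, no closed hyperbolic manifold of dimension at least $5$ was known to satisfy the Singer conjecture in every characteristic.

**Theorem A.** *Let $\Gamma<\operatorname{Isom}(\mathbb H^n)$, $n\ge2$, be a virtually RFRS lattice and let $\mathbb F$ be any field. Then $b_j^{(2)}(\Gamma;\mathbb F)=0$ whenever $j\le 5$ and $2j<n$. If $n\le 12$, then $b_j^{(2)}(\Gamma;\mathbb F)=0$ for all $j\ne n/2$.*

**Theorem B.** *Let $M$ be a closed hyperbolic manifold of dimension $n\in\{5,7,9,11\}$ with virtually RFRS fundamental group. There are a finite cover $M'$ and an epimorphism $\pi_1M'\to\mathbb Z$ whose kernel is an orientable Poincaré duality group of dimension $n-1$ over every field.*

The main tool is a version of Gaboriau's theorem in every characteristic. Call a group *special* if it embeds in a finitely generated right-angled Artin group. Special groups are virtually RFRS [Ag08]. A *coupling* of $\Gamma$ and $\Lambda$ is a nonzero standard measure space with commuting measure-preserving actions, each having a fundamental domain of finite measure.

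**Theorem C.** *Let $\Gamma$ and $\Lambda$ be infinite virtually RFRS groups of type $FP_\infty(\mathbb F)$, at least one of them virtually special. For every coupling $(\Omega,\mu)$ and every $j$,*
$$\frac{b_j^{(2)}(\Gamma;\mathbb F)}{\mu(\Omega/\Gamma)}=\frac{b_j^{(2)}(\Lambda;\mathbb F)}{\mu(\Omega/\Lambda)}.$$

For example, the right-angled Artin group on a flag complex $L$ has $b_j^{(2)}=\tilde b_{j-1}(L;\mathbb F)$ [AOS1, FHL]. So the mod $p$ Betti numbers of $L$ are measure equivalence invariants, up to a common factor.

Theorem C also reduces the remaining odd dimensions to an irrationality statement.

**Corollary D.** *Let $n=2m-1\ge3$. The conclusion of Theorem B holds in dimension $n$ if two virtually RFRS lattices in $\operatorname{Isom}(\mathbb H^n)$ have irrational covolume ratio. In particular, it holds if the following number is irrational:*
$$\frac{\sqrt5\,L(m,\chi_5)}{\zeta(m)}\quad(m\text{ odd}),\qquad\frac{\sqrt3\,L(m,\chi_{-3})}{L(m,\chi_{-4})}\quad(m\text{ even}).$$

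**What is not proved.** I do not show that the kernel in Theorem B is finitely presented or of type $FP$ over $\mathbb Z$. So I do not obtain a fibre bundle, and I do not decide the secondary obstruction of [HL]. The irrationality in Corollary D is expected but, as far as I know, open.

**Outline.** Section 3 extends rank functions to crossed products by free groups. This replaces the von Neumann dimension and gives Theorem C in Section 4. It then suffices to treat one lattice in each dimension. Section 5 shows that the middle homology of a hypersurface cannot inject into the homology of an odd-dimensional manifold unless it is zero. Section 6 uses Euler characteristics to show that the map is either injective or zero. Section 7 shows that hypersurfaces carry all the homology in question.

## 2. Conventions and quoted results

Fix a field $\mathbb F$. Resolutions consist of left modules, and matrices act on row vectors from the right. Let $W_n=O^+(n,1;\mathbb Z)$ be the group of integral isometries of $q=-x_0^2+x_1^2+\dots+x_n^2$ that preserve $\mathbb H^n$.

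**(Q1)** ([JZ], [Gr]; see [FSP, §2].) For a finitely generated RFRS group $\Gamma$, the ring $\mathbb F\Gamma$ embeds in a unique Hughes-free division ring $\mathcal D_\Gamma$, which it generates. This ring is *universal*: the rank of a matrix over $\mathbb F\Gamma$ in $\mathcal D_\Gamma$ is at least its rank under any homomorphism to a division ring. For $\Delta\le\Gamma$, the division closure of $\mathbb F\Delta$ is $\mathcal D_\Delta$. If the index is finite, then $\mathcal D_\Gamma=\mathcal D_\Delta\otimes_{\mathbb F\Delta}\mathbb F\Gamma$.

Put $b_j^{(2)}(\Gamma;\mathbb F)=\dim_{\mathcal D_\Gamma}H_j(\Gamma;\mathcal D_\Gamma)$. By (Q1), the natural map
$$H_j(\Delta;\mathcal D_\Delta)\longrightarrow H_j(\Gamma;\mathcal D_\Gamma)\quad\text{is bijective if }[\Gamma:\Delta]<\infty.\tag{2.1}$$
So the definition extends to virtually RFRS groups by dividing by the index. For groups of type $FP_\infty(\mathbb F)$ the values are rational.

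**(Q2)** (Kielak and Jaikin-Zapirain, in the form given by Okun–Schreve [OS].) Let $\Gamma$ be an infinite RFRS group of type $FP_\infty(\mathbb F)$, and fix $j$. There are a finite-index subgroup $\Gamma'$ and a character $\phi\colon\Gamma'\to\mathbb Z$ such that, for $i\le j$, the module $H_i(\Gamma';\widehat{\mathbb F\Gamma'}^{\phi})$ is free of rank $b_i^{(2)}(\Gamma';\mathbb F)$. Here the Novikov ring $\widehat{\mathbb F\Gamma'}^{\phi}$ consists of the series with finitely many terms in each set $\{\phi\le c\}$.

**(Q3)** ([FSP, Theorem 1.3].) If $\Delta_1$ is torsion-free and virtually compact special, then $\mathbb F\Delta_1$ embeds in a Linnell division ring. Thus, for a normal RFRS subgroup $\Delta$ of finite index, the crossed product $\mathcal D_\Delta*(\Delta_1/\Delta)$ is a division ring.

**(Q4)** The groups $W_n$ are virtually compact special ([BHW], [BW], [Wi]; see [Za, §1] for this formulation). We use compactness only for $n=4,6,8,10$.

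By uniqueness, automorphisms of $\Gamma$ extend to $\mathcal D=\mathcal D_\Gamma$, and inversion extends to an anti-automorphism. Hence the left and right modules $\mathcal D$ define isomorphic local systems. For $\Delta\le\Gamma$, the space $H^j(\Delta;\mathcal D)$ is the $\mathcal D$-dual of
$$H_j(\Delta;\mathcal D)=\mathcal D\otimes_{\mathcal D_\Delta}H_j(\Delta;\mathcal D_\Delta).$$

These spaces vanish when $\Delta$ is virtually $\mathbb Z^r$ with $r\ge1$. So cusps contribute nothing, and orientable finite-volume hyperbolic manifolds satisfy Poincaré duality with these coefficients as if they were closed. In particular, $b_j^{(2)}=b_{n-j}^{(2)}$.

## 3. Rank functions on crossed products

A (Sylvester) *rank function* on a ring $R$ assigns a number $\operatorname{rk}A\ge0$ to each matrix, subject to:

* (R1) $\operatorname{rk}0=0$ and $\operatorname{rk}1=1$;
* (R2) $\operatorname{rk}(AB)\le\min(\operatorname{rk}A,\operatorname{rk}B)$;
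* (R3) $\operatorname{rk}(A\oplus B)=\operatorname{rk}A+\operatorname{rk}B$;
* (R4) $\operatorname{rk}\begin{pmatrix}A&0\\C&B\end{pmatrix}\ge\operatorname{rk}A+\operatorname{rk}B$.

These imply $\operatorname{rk}(A+B)\le\operatorname{rk}A+\operatorname{rk}B$. By [Ma], the formula $\dim(R^m/AR^n)=m-\operatorname{rk}A$ defines a function on finitely presented right modules. It is additive on direct sums, and $\dim M_2\le\dim M_1+\dim M_3$ whenever $M_1\to M_2\to M_3\to0$ is exact.

### 3.1 Lengths

We first pass to an abelian category, following Crawley-Boevey [CB]. Consider additive functors from finitely presented right $R$-modules to abelian groups, and put $h_M=\operatorname{Hom}(M,-)$. A functor is *coherent* if it is the cokernel of a map $h_{M_2}\to h_{M_1}$. Coherent functors are closed under finite direct sums, kernels and cokernels, and the $h_M$ are projective [Au].

A coherent functor $\Phi$ has a resolution
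$$0\to h_{M_3}\to h_{M_2}\to h_{M_1}\to\Phi\to0,\qquad M_3=\operatorname{coker}(M_1\to M_2).$$
Define
$$\ell(\Phi)=\dim M_1-\dim M_2+\dim M_3\ge0.$$
This is well defined by Schanuel's lemma and additive on short exact sequences by the horseshoe lemma. Let $U=h_R$ be the forgetful functor. A matrix $A$ gives a map $U^m\to U^n$ with kernel $h_{R^m/AR^n}$, so its image has length $\operatorname{rk}A$.

For a complex $C$ of finitely generated projective left $R$-modules, put
$$b_j(C)=\ell\big(H_j(-\otimes_RC)\big).$$
This is a chain homotopy invariant. If the $C_i$ are free of ranks $c_i$, then
$$b_j(C)=c_j-\operatorname{rk}d_j-\operatorname{rk}d_{j+1}.\tag{3.1}$$
The same formula holds for projective modules, with ranks read as lengths of images.

### 3.2 Free groups

**Theorem 3.1.** *Let a free group $F$ with basis $\mathcal B$, possibly infinite, act on a ring $R$ preserving a rank function. Then the rank function extends to $S=R\rtimes F$. The extension can be chosen invariant under all automorphisms of $S$ that preserve $(R,\operatorname{rk})$ and permute $\mathcal B$.*

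The function $f$ below is modelled on Bowen's $f$-invariant [Bo]. The resulting formula for the rank resembles Friedman's maximum excess [Fr].

*Proof.* Let $P$ be the functor $P(M)=M\otimes_RS=\bigoplus_{g\in F}M\otimes g$. For finite $T\subset F$, let $P_T\cong U^{|T|}$ be the part supported on $T$, and write $P_1=P_{\{1\}}$. Call a subfunctor $V\subset P^n$ *finite* if it is a coherent subfunctor of some $P_T^n$.

Matrices over $S$ give maps $P^m\to P^n$. Finite subfunctors are closed under sums, intersections, images under matrices, and intersections with kernels of matrices.

For $g\in F$, let ${}^gM$ be $M$ with the action $x*r=x\,g^{-1}(r)$. The map $x\otimes u\mapsto x\otimes gu$ is an isomorphism $P(M)\to P({}^gM)$ of right $S$-modules. Define $(gV)({}^gM)$ to be the image of $V(M)$. This is an action of $F$ on finite subfunctors. It commutes with the operations above and satisfies $gP_T=P_{gT}$. It preserves $\ell$, because $\dim{}^gM=\dim M$.

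For finite $V$ put
$$f(V)=\ell(V)-\sum_{s\in\mathcal B}\ell(V\cap sV).$$
Only finitely many terms are nonzero. Call $T\subset F$ a *tree* if it is finite, contains $1$, and is connected by the edges $\{g,sg\}$. A tree has $|T|-1$ edges, so $f(P_T^n)=n$. We prove three inequalities.

**(a)** *For a matrix $A$, we have $f(V)\ge f(V\cap\ker A)+f(VA)$.*

Put $K=V\cap\ker A$. Then $\ell(V)=\ell(K)+\ell(VA)$, while
$$\ell(V\cap sV)=\ell(K\cap sK)+\ell((V\cap sV)A)\le\ell(K\cap sK)+\ell(VA\cap sVA).$$

**(b)** *If $W\subset V$ are finite and $T$ is a tree, then $f(V+\sum_{g\in T}gW)\le f(V)$.*

Adding one translate at a time, it suffices to treat $V'=V+tW$ with $t\in\mathcal B^{\pm1}$. The length increases by $e=\ell(tW)-\ell(V\cap tW)$. Now $V'\cap tV'$ contains $(V\cap tV)+tW$, which has length $\ell(V\cap tV)+e$. Also $\ell(V\cap tV)=\ell(V\cap t^{-1}V)$, and likewise for $V'$. So one subtracted term increases by at least $e$, and none decreases.

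**(c)** *We have $f(V)\ge\ell(V\cap P_1^n)\ge0$.*

Choose a tree $T$ with $V\subset P_T^n$. By (b),
$$n=f(P_T^n)\le f(V+P_1^n)\le f(V)+n-\ell(V\cap P_1^n).$$

Now define, for an $m\times n$ matrix $A$ over $S$,
$$\operatorname{rk}_SA=\inf\{f(V): V\subset P^n\text{ finite},\ V\supset P_1^mA\}.$$
This is nonnegative by (c). If $A$ has entries in $R$, then (c) gives $\operatorname{rk}_SA\ge\operatorname{rk}A$, and $V=P_1^mA$ gives equality. This proves (R1) and the extension property.

If $V$ is admissible for $A$, then $VB$ is admissible for $AB$, and $f(VB)\le f(V)$ by (a) and (c). If $V$ is admissible for $B$, choose a tree $T$ with $P_1^mA\subset P_T^n$. Then $V+P_T^nB$ is admissible for $AB$, and its $f$-value is at most $f(V)$ by (b). This proves (R2).

Applying (a) to the projection onto the second block of columns proves (R4). Together with $f(V\oplus V')=f(V)+f(V')$, this gives (R3). The construction depends only on $(R,\operatorname{rk},\mathcal B)$ inside $S$, which gives the invariance. ∎

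For a probability space $(X,\nu)$, let $\mathcal A(X)$ be the ring of measurable functions $X\to\mathbb F$ with finitely many values, modulo null sets. Suppose $\Gamma$ acts preserving $\nu$. Call a rank function on $\mathcal A(X)\rtimes\Gamma$ *measured* if $\operatorname{rk}(1_B)=\nu(B)$ for all measurable $B$.

**Corollary 3.2.** *If $\Gamma$ is special, then $\mathcal A(X)\rtimes\Gamma$ has a measured rank function.*

*Proof.* We first show that an invariant rank function on any ring $R$ extends to $R\rtimes G$ when $G$ is a finitely generated right-angled Artin group. Choose a standard generator $v$. Let $G'$ be generated by the others and $C$ by the neighbours of $v$. Then
$$G=\langle G',v\mid[v,C]=1\rangle=F\rtimes G',$$
where $F$ is free on the set $G'/C$ and $G'$ permutes this basis. Theorem 3.1 gives a $G'$-invariant rank function on $R\rtimes F$. Since $R\rtimes G=(R\rtimes F)\rtimes G'$, induction on the number of generators applies.

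Now embed $\Gamma$ in such a $G$, and let $X'$ be the coinduced probability $G$-space. It has a measure-preserving $\Gamma$-map to $X$. Extend the rank function $A\mapsto\int\operatorname{rank}A(x)\,dx$ from $\mathcal A(X')$ to $\mathcal A(X')\rtimes G$, and restrict to $\mathcal A(X)\rtimes\Gamma$. ∎

## 4. Proof of Theorem C

Fix $j$. Given a measured rank function on $S=\mathcal A(X)\rtimes\Gamma$, put $b_j(\Gamma;\operatorname{rk})=b_j(S\otimes_{\mathbb F\Gamma}C)$, where $C$ is a resolution of $\mathbb F$ by finitely generated free modules.

**Lemma 4.1.** *Suppose that $\Gamma$ itself has a character $\phi$ as in (Q2). For every measured rank function $\operatorname{rk}$ on $S$ there is a measured rank function $\operatorname{rk}^\phi$ on $S$ with*
$$b_j(\Gamma;\operatorname{rk})\ge b_j(\Gamma;\operatorname{rk}^\phi)=b_j^{(2)}(\Gamma;\mathbb F).$$

*Proof.* We use a form of Jaikin-Zapirain's natural extension [JZ]. Let $z$ be a central variable and $J_N$ the companion matrix of $z^N$. For a matrix $A=\sum A_iz^i$ over $S[[z]]$, put $A(J_N)=\sum A_i\otimes J_N^i$. Taking the limit along a fixed nonprincipal ultrafilter, we obtain a rank function
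$$\operatorname{rk}_zA=\lim_N\tfrac1N\operatorname{rk}A(J_N).$$
Since $J_N$ has corank one, $\operatorname{rk}_z(zA)=\operatorname{rk}_zA$. So $\operatorname{rk}_z$ extends to $S((z))$ by clearing denominators.

We claim that $\operatorname{rk}_zA\ge\operatorname{rk}A(1)$ for Laurent polynomial matrices. We may assume that $A$ is polynomial. Let $J'_N$ be the companion matrix of $(z-1)^N$. It differs from $J_N$ by a scalar matrix of rank at most one. Hence $\operatorname{rk}A(J'_N)-\operatorname{rk}A(J_N)$ is bounded independently of $N$. As $J'_N$ is conjugate over $\mathbb F$ to a unitriangular matrix, (R4) gives $\operatorname{rk}A(J'_N)\ge N\operatorname{rk}A(1)$. The claim follows.

Let $\operatorname{rk}^\phi$ be the pullback of $\operatorname{rk}_z$ under
$$S\to S((z)),\qquad a\gamma\mapsto a\gamma z^{\phi(\gamma)}.$$
It is measured, and $\operatorname{rk}^\phi\ge\operatorname{rk}$ by the claim. Now (3.1) gives the inequality.

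On $\mathbb F\Gamma$, the displayed map factors through the Novikov ring. Over that ring the complex has free homology in degrees at most $j$, so it splits in those degrees. After extending scalars to $S((z))$, its $j$-th homology functor is therefore $U^b$ with $b=b_j^{(2)}(\Gamma;\mathbb F)$. This gives the equality. ∎

The next argument follows the algebraic proofs of Gaboriau's theorem by Sauer [Sa] and Thom [Th].

**Proposition 4.2.** *Let $(\Omega,\mu)$ be an ergodic coupling of groups $\Gamma,\Lambda$ of type $FP_\infty(\mathbb F)$. Give $X=\Omega/\Lambda$ and $Y=\Omega/\Gamma$ their normalised measures, and put $c=\mu(Y)/\mu(X)$. For every measured rank function $\operatorname{rk}$ on $\mathcal A(X)\rtimes\Gamma$ there is a measured rank function $\operatorname{rk}'$ on $\mathcal A(Y)\rtimes\Lambda$ with*
$$b_j(\Gamma;\operatorname{rk})=c\,b_j(\Lambda;\operatorname{rk}').$$

*Proof.* Identify $X$ and $Y$ with fundamental domains, and put $G=\Gamma\times\Lambda$. A map into a vector space is called measurable if it is constant on the pieces of a countable measurable partition.

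*Step 1: a category.* For $\mathbb FG$-modules $V,W$, a morphism $T\colon V\to W$ is a family of linear maps $(T_\omega)_{\omega\in\Omega}$, modulo null sets. We require that $T_{g\omega}(gv)=gT_\omega(v)$ and that each map $\omega\mapsto T_\omega(v)$ is measurable. We compose morphisms from left to right.

Let $P=\mathbb F\Gamma$ and $Q=\mathbb F\Lambda$, with the other group acting trivially in each case. A morphism $P\to W$ is freely determined by the measurable map $X\to W$, $x\mapsto T_x(1)$. The same holds for $Q$, with $Y$ in place of $X$. Hence a morphism from $P^a$ or $Q^a$ whose values lie in the image of a $G$-map lifts through that map.

Take resolutions $C$ and $C'$ of $\mathbb F$ by finite powers of $P$ and of $Q$ respectively. By the lifting property and the usual comparison argument, they are chain homotopy equivalent in this category.

*Step 2: extending the rank.* The ring $E=\operatorname{End}(P)$ consists of the measurable maps $X\to\mathbb F\Gamma$, with the crossed product multiplication. The maps with finitely many values form $S=\mathcal A(X)\rtimes\Gamma$. Likewise $\operatorname{End}(Q)$ contains $\mathcal A(Y)\rtimes\Lambda$.

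Let $T$ be a matrix over $E$ with $a$ rows. There are sets $B\subset X$, with $\nu(B)$ arbitrarily close to $1$, for which $1_BT$ has entries in $S$. For two such sets,
$$|\operatorname{rk}(1_BT)-\operatorname{rk}(1_{B'}T)|\le a\,\nu(B\triangle B').$$
So we may define $\operatorname{rk}T=\lim_{\nu(B)\to1}\operatorname{rk}(1_BT)$.

Axioms (R1), (R3) and (R4) pass to the limit. For (R2), choose $B_0$ for $T$, and let $\Sigma\subset\Gamma$ be the finite support of $1_{B_0}T$. Then choose $B'$ for $T'$, and put $B=B_0\cap\bigcap_{\gamma\in\Sigma}\gamma B'$. We have $1_BTT'=(1_BT)(1_{B'}T')$, with $\nu(B)$ as close to $1$ as we like. This proves (R2).

*Step 3: $Q$ is a retract of $P^N$.* Choose an integer $N\ge c$. There are a countable partition $Y=\bigsqcup Y_a$ modulo null sets, elements $g_a\in G$ and indices $n_a\le N$ such that the sets $g_aY_a\times\{n_a\}$ are disjoint subsets of $X\times\{1,\dots,N\}$.

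To see this, enumerate the pairs $(g_a,n_a)$ and take each $Y_a$ as large as possible. If a subset of $Y$ of positive measure remained, then so would a subset of $X\times\{1,\dots,N\}$. By ergodicity, some pair would match parts of these remainders, a contradiction.

Let $e_1,\dots,e_N$ be the basis of $P^N$. Define $s\colon Q\to P^N$ and $r\colon P^N\to Q$ by
$$s_y(1)=g_a^{-1}e_{n_a},\qquad r_{g_ay}(e_{n_a})=g_a\cdot1\qquad(y\in Y_a),$$
with $r_x(e_i)=0$ for all other pairs $(x,i)$, $x\in X$. Then $sr=\mathrm{id}_Q$. For $B\subset Y$, the matrix $r1_Bs$ is diagonal. Its entries are indicator functions of sets of total $\mu$-measure $\mu(B)$. Hence
$$\operatorname{rk}'(T)=c^{-1}\operatorname{rk}(rTs)$$
defines a rank function on $\operatorname{End}(Q)$ whose restriction to $\mathcal A(Y)\rtimes\Lambda$ is measured.

Finally, $\operatorname{Hom}(P,C)$ and $\operatorname{Hom}(P,C')$ are homotopy equivalent complexes of finitely generated projective $E$-modules. By (3.1), their $j$-th Betti numbers are $b_j(\Gamma;\operatorname{rk})$ and $c\,b_j(\Lambda;\operatorname{rk}')$. ∎

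*Proof of Theorem C.* Both sides of the identity are unchanged on passing to finite-index subgroups. So we may assume that $\Gamma$ is special and that both groups are RFRS and have characters as in (Q2). With denominators cleared, the identity is linear in $\mu$. By ergodic decomposition [Fu, Lemma 2.2], we may assume that the coupling is ergodic.

Corollary 3.2 and Lemma 4.1 give a measured rank function with $b_j(\Gamma;\operatorname{rk})=b_j^{(2)}(\Gamma;\mathbb F)$. By Proposition 4.2, and Lemma 4.1 for $\Lambda$,
$$b_j^{(2)}(\Gamma;\mathbb F)=c\,b_j(\Lambda;\operatorname{rk}')\ge c\,b_j^{(2)}(\Lambda;\mathbb F).$$
Specialness was used only to produce some measured rank function. We now have one for $\Lambda$, namely $\operatorname{rk}'$. Exchanging the two groups gives the reverse inequality. ∎

The group $\operatorname{Isom}(\mathbb H^n)$ with Haar measure is a coupling of any two of its lattices. Comparing with $W_n$ gives the following.

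**Corollary 4.3.** *The number $\beta_j(n)=b_j^{(2)}(\Gamma;\mathbb F)/\operatorname{vol}(\Gamma\backslash\mathbb H^n)$ is the same for all virtually RFRS lattices $\Gamma$.*

## 5. The middle homology of a hypersurface

**Lemma 5.1.** *Let a finitely generated RFRS group $\Gamma$ be an HNN extension of $A$ over $\Delta$ with stable letter $t$, so that $\Delta,\ t\Delta t^{-1}\le A$. Put $\mathcal D=\mathcal D_\Gamma$. For every left $\mathcal D$-vector space $V$, the map*
$$\mathcal D\otimes_{\mathcal D_\Delta}V\longrightarrow\mathcal D\otimes_{\mathcal D_A}V,\qquad x\otimes y\longmapsto x\otimes y-xt^{-1}\otimes ty,$$
*is injective.*

*Proof.* It suffices to take $V=\mathcal D$. Let $\alpha\colon\mathcal D_\Delta\to\mathcal D_A$ be conjugation by $t$, and form the ring
$$\mathcal S=\mathcal D_A\langle t^{\pm1}\mid td=\alpha(d)t\ \text{ for }d\in\mathcal D_\Delta\rangle.$$
An HNN extension of division rings is a free ideal ring ([Di]; see also [FSP, §3]). So $\mathcal S$ has a universal division ring of fractions $\mathcal U$, which is a universal localisation of $\mathcal S$ at a set of square matrices [Co, Chapter 7].

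There are natural maps $\mathbb F\Gamma\to\mathcal S\to\mathcal D$. By the universality of $\mathcal U$ and that of $\mathcal D$, every matrix over $\mathbb F\Gamma$ has the same rank in both. Both are generated by $\mathbb F\Gamma$ as division rings, so they are isomorphic over $\mathbb F\Gamma$ [Co, Chapter 7]. The isomorphism is the identity on $\mathcal D_A$, which is generated by $\mathbb FA$. Thus $\mathcal D$ is a universal localisation of $\mathcal S$.

Consider the bimodule $\mathcal M=\mathcal D\otimes_{\mathcal D_\Delta}\mathcal D$. The rules
$$\partial(\mathcal D_A)=0,\qquad\partial t=t\otimes1$$
respect the relations of $\mathcal S$, so they define a derivation $\mathcal S\to\mathcal M$. Equivalently, they define a homomorphism from $\mathcal S$ to the square-zero extension $\mathcal D\oplus\mathcal M$. A matrix over this extension is invertible if it is invertible modulo $\mathcal M$. Hence $\partial$ extends to $\mathcal D$.

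The map $x\otimes y\mapsto-x\,\partial y$ is well defined on $\mathcal D\otimes_{\mathcal D_A}\mathcal D$. It is a left inverse to the map in the statement, since
$$-x\,\partial y+xt^{-1}(t\otimes y+t\,\partial y)=x\otimes y.\qquad∎$$

**Proposition 5.2.** *Let $M$ be an orientable finite-volume hyperbolic $(2k+1)$-manifold, $k\ge1$, with RFRS fundamental group $\Gamma$. Let $N\subset M$ be a connected, properly embedded, two-sided, nonseparating totally geodesic hypersurface of finite volume, with group $\Delta$. If*
$$\iota\colon H_k(\Delta;\mathcal D_\Delta)\longrightarrow H_k(\Gamma;\mathcal D_\Gamma)$$
*is injective, then it is zero.*

*Proof.* Cutting along $N$ gives an HNN splitting as in Lemma 5.1. Its Mayer–Vietoris sequence contains
$$H_{k+1}(\Gamma;\mathcal D)\xrightarrow{\ \delta\ }\mathcal D\otimes_{\mathcal D_\Delta}H_k(\Delta;\mathcal D_\Delta)\xrightarrow{\ u\ }\mathcal D\otimes_{\mathcal D_A}H_k(A;\mathcal D_A).$$
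Put $V=H_k(\Gamma;\mathcal D)$. Following $u$ by the natural map to $\mathcal D\otimes_{\mathcal D_A}V$ gives
$$x\otimes y\longmapsto x\otimes\iota y-xt^{-1}\otimes t\,\iota y.$$
This is $1\otimes\iota$ followed by the map of Lemma 5.1. If $\iota$ is injective, then so is $u$, and therefore $\delta=0$.

The map $\delta$ is intersection with $N$. Poincaré duality identifies it with the restriction $H^k(\Gamma;\mathcal D)\to H^k(\Delta;\mathcal D)$. This restriction is dual to $H_k(\Delta;\mathcal D)\to H_k(\Gamma;\mathcal D)$, which must therefore vanish. Hence $\iota=0$. ∎

## 6. Euler characteristics

**Lemma 6.1.** *For $2\le k\le5$ there are finitely many torsion-free lattices $\Delta_i<O^+(2k,1;\mathbb Q)$, each preserving a $\mathbb Z$-lattice in $\mathbb Q^{2k+1}$, whose Euler characteristics have greatest common divisor $1$.*

*Proof.* Siegel's formula, as evaluated in [RT97], gives
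$$|\chi(W_{2k})|=(1\pm2^{-k})\prod_{i=1}^k|\zeta(1-2i)|,$$
with the plus sign exactly when $k\equiv0,1\pmod 4$. The values are in the table.

| $k$ | $\lvert\chi(W_{2k})\rvert$ | $O_k$ | odd part of $\lvert O_k\rvert$ |
|---|---|---|---|
| 2 | $1/(2^7\cdot3\cdot5)$ | $O_4^-(2)$ | $3\cdot5$ |
| 3 | $1/(2^{10}\cdot3^4\cdot5)$ | $O_6^-(2)$ | $3^4\cdot5$ |
| 4 | $17/(2^{15}\cdot3^5\cdot5^2\cdot7)$ | $O_8^+(2)$ | $3^5\cdot5^2\cdot7$ |
| 5 | $1/(2^{18}\cdot3^5\cdot5^2\cdot7)$ | $O_{10}^+(2)$ | $3^5\cdot5^2\cdot7\cdot17\cdot31$ |

Here $O_k$ is the orthogonal group of the form $q/2\bmod2$ on the vectors of even weight in $\mathbb F_2^{2k+1}$. This quadratic space is the reduction of the lattice $(3,1,\dots,1)^\perp$, which is $A_4$, $E_6$, $E_8$ or $E_{10}$. That determines the types in the table. The reduction of $W_{2k}$ modulo $2$ fixes $(1,\dots,1)$, so it embeds in $O_k$.

Let $\Delta_1\le W_{2k}$ consist of the matrices congruent to $\pm I$ modulo $3$. It is torsion-free by Minkowski's lemma, because $-I\notin W_{2k}$. Its index divides
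$$\tfrac12|O_{2k+1}(3)|=3^{k^2}\prod_{i=1}^k(3^{2i}-1).$$
The factors $3^{2i}-1$ for $i=1,\dots,5$ are
$$2^3,\quad2^4\cdot5,\quad2^3\cdot7\cdot13,\quad2^5\cdot5\cdot41,\quad2^3\cdot11^2\cdot61.$$
So the $2$-part of the index is at most $2^7,2^{10},2^{15},2^{18}$ for $k=2,3,4,5$. Hence the integer $\chi(\Delta_1)$ is odd and prime to $31$. For $k\ne4$ it is also prime to $17$.

Let $\Delta_2\le W_{2k}$ be the principal congruence subgroup of level $4$. It is torsion-free, and the odd part of its index divides $|O_k|$. By the table, every prime factor of $\chi(\Delta_2)$ lies in $\{2,17,31\}$. This settles $k\ne4$, and for $k=4$ it leaves only the prime $17$.

For $k=4$, use the Coxeter simplex group $[3^{4,3,1}]$. It has covolume $\pi^4/4572288000$ [JKRT], so its Euler characteristic is $1/696729600$. It preserves the lattice $E_7\oplus II_{1,1}$. Over $\mathbb Q$ this form is equivalent to $\langle2\rangle\oplus I_{7,1}$, and hence to $2q$. So the group is conjugate into $O^+(8,1;\mathbb Q)$. Let $\Delta_3$ be its principal congruence subgroup of level $3$. Its index divides $|O_9(3)|$, so $17\nmid\chi(\Delta_3)$. ∎

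Let $n=2k+1$ and let $H\subset\mathbb H^n$ be the hyperplane $x_n=0$. Take any RFRS group $\Gamma$ commensurable with $W_n$, and any finite-index subgroup $\Delta$ of the stabiliser $\Gamma_H$. By (2.1), the map
$$\iota\colon H_k(\Delta;\mathcal D_\Delta)\longrightarrow H_k(\Gamma;\mathcal D_\Gamma)$$
does not depend on these choices, as a map of abelian groups.

**Proposition 6.2.** *Let $2\le k\le5$, and suppose that $\beta_i(2k)=0$ for all $i<k$. Then $\iota=0$.*

*Proof.* By the hypothesis and duality, $H_k(\Delta;\mathcal D_\Delta)$ has dimension $|\chi(\Delta)|\ne0$. Put
$$\theta=\frac{\dim_{\mathcal D_\Delta}\ker\iota}{|\chi(\Delta)|}\in[0,1].$$
Numerator and denominator both scale with the index, so $\theta$ is independent of the choices.

*Step 1: $\theta$ is an integer.* Let $\Delta_i$ be as in Lemma 6.1, preserving a lattice $L_i$. Then $\Delta_i$ lies in $O^+(L_i\oplus\mathbb Ze_n)$, which is commensurable with $W_n$. Choose $\Gamma$ normal of finite index in this group, and take $\Delta=\Gamma\cap\Delta_i$.

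An element $g\in\Delta_i$ acts on both $\mathcal D_\Delta\otimes_\Delta C_*(H)$ and $\mathcal D_\Gamma\otimes_\Gamma C_*(\mathbb H^n)$ by
$$d\otimes c\longmapsto gdg^{-1}\otimes gc.$$
For $g\in\Delta$ this is scalar multiplication by $g$. Thus $\ker\iota$ is a module over $\mathcal D_\Delta*(\Delta_i/\Delta)$, which is a division ring by (Q3) and (Q4). Its $\mathcal D_\Delta$-dimension is therefore divisible by $[\Delta_i:\Delta]$. This says that $\theta\,\chi(\Delta_i)\in\mathbb Z$. By Lemma 6.1, $\theta\in\{0,1\}$. So $\iota$ is injective or zero.

*Step 2: Proposition 5.2 applies for a suitable $\Gamma$.* This is the standard argument of Millson and Long. Choose $\Gamma$ normal in $W_n$ and contained in the principal congruence subgroup of level $3$. Then $\Gamma$ preserves orientation, and $\Delta=\Gamma_H$ is the stabiliser of the vector $e_n$.

Let $\sigma$ be the reflection in $H$. If $\gamma H$ meets $H$, then $\gamma\sigma\gamma^{-1}\sigma\in\Gamma$ has a fixed point. It is therefore trivial, and $\gamma H=H$. So $N=\Delta\backslash H$ is embedded and two-sided.

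If $N$ separates, then $\Gamma=A*_\Delta B$, and $A\ne\Delta\ne B$ because the volume is finite. In some congruence quotient, the image of $\Delta$ is proper in the images of $A$ and $B$. In the corresponding cover, the graph dual to the preimage of $N$ is finite and edge-transitive, with all valences at least $2$. So no lift of $N$ separates.

Proposition 5.2 now shows that $\iota=0$ in the injective case as well. ∎

The method stops at $k=5$ because the prime $691$ divides the numerator of $\zeta(-11)$.

## 7. Proofs of the main results

Let $\mathcal H$ be the orbit of the hyperplane $x_n=0$ under $O^+(n,1;\mathbb Q)$. It is dense in the space of hyperplanes. Let $Z$ be its nerve, whose ordered $p$-simplices are the tuples $(H_0,\dots,H_p)$ with a common point in $\mathbb H^n$.

**Lemma 7.1.** *The reduced homology of $Z$ vanishes in degrees at most $n-2$.*

*Proof.* A cycle involves only a finite family $\mathcal H_0$. By density, there is a compact convex polytope $K$, bounded by members of $\mathcal H$, whose interior meets every nonempty intersection of members of $\mathcal H_0$. Let $\mathcal H_1$ consist of $\mathcal H_0$ and the bounding hyperplanes of $K$.

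The nerve of $\{H\cap K:H\in\mathcal H_1\}$ is a subcomplex of $Z$ containing the cycle. By the nerve theorem, it is homotopy equivalent to $K\cap\bigcup\mathcal H_1$. This is the $(n-1)$-skeleton of a polyhedral subdivision of a ball, so it is $(n-2)$-connected. ∎

*Proof of Theorem A.* We prove by induction on $n$ that $\beta_j(n)=0$ whenever $j\le5$ and $2j<n$. The rest follows by duality. The noncritical part of this induction is analogous to the reduction to odd dimensions in [AOS2].

Degree $0$ is immediate, since the groups are infinite. We have $\beta_1(3)=0$ by Corollary 4.3 and the mapping torus theorem [Fi, Theorem 6.4], applied to an RFRS cover of the figure-eight knot complement.

Now let $n\ge4$, and let $\Gamma\le W_n$ be an RFRS subgroup of finite index. Put $\mathcal D=\mathcal D_\Gamma$. The action on $Z$ gives a spectral sequence with
$$E^1_{p,i}=\bigoplus_{\tau\in\Gamma\backslash Z_p}H_i(\Gamma_\tau;\mathcal D).$$
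By Lemma 7.1, it computes $H_j(\Gamma;\mathcal D)$ for $j\le n-2$. This includes all the degrees under consideration.

Suppose $p+i=j$. The hyperplanes of $\tau$ meet in a rational subspace of dimension $d$, where
$$n-1\ge d\ge n-1-p\ge n-1-j\ge2.$$
By the theorem of Borel and Harish-Chandra, $\Gamma_\tau$ acts on this subspace as a lattice. The action is faithful because $\Gamma$ is discrete and torsion-free. Also $\Gamma_\tau$ is RFRS. So, by induction and Corollary 4.3, $H_i(\Gamma_\tau;\mathcal D)=0$ whenever $2i<d$.

If $p\ge1$, then $2i\le n-1-2p<d$. All those terms vanish, and hence
$$\bigoplus_{H\in\Gamma\backslash\mathcal H}H_j(\Gamma_H;\mathcal D)\longrightarrow H_j(\Gamma;\mathcal D)$$
is surjective.

If $2j<n-1$, the source vanishes. Otherwise $n=2j+1$ with $2\le j\le5$. The group $O^+(n,1;\mathbb Q)$ commensurates $W_n$, so Proposition 6.2 applies, after conjugation, to each $H\in\mathcal H$. Its hypothesis holds by induction. Thus the displayed map is zero. In both cases $H_j(\Gamma;\mathcal D)=0$, so $\beta_j(n)=0$. ∎

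*Proof of Theorem B.* Pass to an orientable finite cover with RFRS group. By Theorem A, all its $L^2$-Betti numbers vanish over every field. Now apply [FIK, Theorem B]: an RFRS orientable Poincaré duality group of dimension $n$ whose $L^2$-Betti numbers vanish over all prime fields has a finite-index subgroup mapping onto $\mathbb Z$, with kernel an orientable Poincaré duality group of dimension $n-1$ over all fields. ∎

*Proof of Corollary D.* For every virtually RFRS lattice $\Gamma$, the number $\beta_j(n)\operatorname{vol}(\Gamma\backslash\mathbb H^n)$ is rational. An irrational covolume ratio therefore forces $\beta_j(n)=0$ for all $j$ and all fields. We conclude as in Theorem B.

For odd squarefree $d>0$, the unit group of $-dx_0^2+x_1^2+\dots+x_n^2$ is virtually special [BHW]. By [RT13, Theorem 4], its covolume is a rational multiple of $\sqrt d\,L(m,\chi)$, where $\chi$ is the character of $\mathbb Q\big(\sqrt{(-1)^{m-1}d}\big)$. Take $d=1,5$ when $m$ is odd and $d=1,3$ when $m$ is even. ∎

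## References

* [Ag08] I. Agol, *Criteria for virtual fibering*, J. Topol. 1 (2008).
* [Ag13] I. Agol, *The virtual Haken conjecture*, Doc. Math. 18 (2013).
* [Au] M. Auslander, *Coherent functors*, Proc. Conf. Categorical Algebra (La Jolla, 1965).
* [AOS1] G. Avramidi, B. Okun, K. Schreve, *Mod $p$ and torsion homology growth in nonpositive curvature*, Invent. Math. 226 (2021).
* [AOS2] G. Avramidi, B. Okun, K. Schreve, *Homology growth, hyperbolization, and fibering*, Geom. Funct. Anal. 34 (2024).
* [BHW] N. Bergeron, F. Haglund, D. Wise, *Hyperplane sections in arithmetic hyperbolic manifolds*, J. London Math. Soc. 83 (2011).
* [BW] N. Bergeron, D. Wise, *A boundary criterion for cubulation*, Amer. J. Math. 134 (2012).
* [Bo] L. Bowen, *A measure-conjugacy invariant for free group actions*, Ann. of Math. 171 (2010).
* [Co] P. M. Cohn, *Free Ideal Rings and Localization in General Rings*, Cambridge, 2006.
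* [CB] W. Crawley-Boevey, *Additive functions on locally finitely presented Grothendieck categories*, Comm. Algebra 22 (1994).
* [Di] W. Dicks, *The HNN construction for rings*, J. Algebra 81 (1983).
* [Do] J. Dodziuk, *$L^2$ harmonic forms on rotationally symmetric Riemannian manifolds*, Proc. Amer. Math. Soc. 77 (1979).
* [Fi] S. Fisher, *Improved algebraic fibrings*, Compos. Math. 160 (2024).
* [FHL] S. Fisher, S. Hughes, I. Leary, *Homological growth of Artin kernels in positive characteristic*, Math. Ann. 389 (2024).
* [FIK] S. Fisher, G. Italiano, D. Kielak, *Virtual fibring of Poincaré-duality groups*, arXiv:2506.14666.
* [FSP] S. Fisher, P. Sánchez-Peralta, *Division rings for group algebras of virtually compact special groups and 3-manifold groups*, arXiv:2303.08165.
* [Fr] J. Friedman, *Sheaves on graphs, their homological invariants, and a proof of the Hanna Neumann conjecture*, Mem. Amer. Math. Soc. 233 (2015).
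* [Fu] A. Furman, *Gromov's measure equivalence and rigidity of higher rank lattices*, Ann. of Math. 150 (1999).
* [Ga] D. Gaboriau, *Invariants $\ell^2$ de relations d'équivalence et de groupes*, Publ. Math. IHÉS 95 (2002).
* [Gr] J. Gräter, *Free division rings of fractions of crossed products of groups with Conradian left-orders*, Forum Math. 32 (2020).
* [Guo] L. Guo, *Infinitely many commensurability classes of hyperbolic 7-manifolds that fiber over the circle*, arXiv:2611.30871.
* [HL] S. Hughes, W. Lück, *Twisted $L^2$-torsion functions obstruct fibring over the circle*, arXiv preprint, November 2026.
* [IMM] G. Italiano, B. Martelli, M. Migliorini, *Hyperbolic 5-manifolds that fiber over $S^1$*, Invent. Math. 231 (2023).
* [JZ] A. Jaikin-Zapirain, *The universality of Hughes-free division rings*, Selecta Math. 27 (2021).
* [JKRT] N. Johnson, R. Kellerhals, J. Ratcliffe, S. Tschantz, *The size of a hyperbolic Coxeter simplex*, Transform. Groups 4 (1999).
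* [Ki20] D. Kielak, *Residually finite rationally solvable groups and virtual fibring*, J. Amer. Math. Soc. 33 (2020).
* [Ki25] D. Kielak, *Virtual fibring of manifolds and groups*, arXiv:2510.01805.
* [Ma] P. Malcolmson, *Determining homomorphisms to skew fields*, J. Algebra 64 (1980).
* [OS] B. Okun, K. Schreve, *Orders and fibering*. See also S. Fisher, M. Linton, P. Sánchez-Peralta, *Coherent RFRS groups*, arXiv:2603.16763, §2.3.
* [RT97] J. Ratcliffe, S. Tschantz, *Volumes of integral congruence hyperbolic manifolds*, J. Reine Angew. Math. 488 (1997).
* [RT13] J. Ratcliffe, S. Tschantz, *On volumes of hyperbolic Coxeter polytopes and quadratic forms*, arXiv:1203.6648.
* [Sa] R. Sauer, *$L^2$-Betti numbers of discrete measured groupoids*, Internat. J. Algebra Comput. 15 (2005).
* [Th] A. Thom, *$L^2$-invariants and rank metric*, in $C^*$-algebras and Elliptic Theory II, Birkhäuser, 2008.
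* [Wi] D. Wise, *The Structure of Groups with a Quasiconvex Hierarchy*, Princeton, 2021.
* [Za] P. Zalesskii, *The profinite completion of relatively hyperbolic virtually special groups*, arXiv:2205.13201.
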